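\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Rb}{\overline{\mathbb{R}}{}}
\newcommand{\Le}{\mathcal{L}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Uniformization and weak tangents]{Quasisymmetric uniformization and weak tangents in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30L10, Secondary 30C65, 57N45}

\begin{abstract}
Kinneberg \cite{Kin} characterized quasicircles by their weak tangents, and Wu \cite{Wu} showed that the same test fails for spheres of higher dimension. We prove that for $n\geq 3$, $n\neq 4$, the missing condition is porosity of the singular set. A doubling and linearly locally contractible metric $n$-sphere is quasisymmetric to the round sphere if and only if its weak tangents are uniformly quasisymmetric to $\R^n$ and every ball contains a uniformly quasisymmetric Euclidean ball of comparable size. The proof also gives a quasisymmetric Reifenberg theorem. An example shows that Ahlfors $n$-regularity cannot replace porosity.
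\end{abstract}

\maketitle

\section{Introduction}

Deciding which metric spaces have quasisymmetric coordinates is one of the basic problems of analysis on metric spaces, see \cite{BK}, \cite{Hei} and \cite{SemGood}.

Given a homeomorphism $\eta$ of $[0,\infty)$, an embedding $f$ between metric spaces is \emph{$\eta$-quasisymmetric} if
\[
\frac{d(f(x),f(y))}{d(f(x),f(z))}\leq \eta\left(\frac{d(x,y)}{d(x,z)}\right)
\]
for all distinct $x,y,z$. A \emph{metric $n$-sphere} is a metric space homeomorphic to the round sphere $\Sp^n$. It is a \emph{quasisphere} if the homeomorphism can be chosen quasisymmetric.

In dimension two the problem is governed by moduli of path families. Bonk and Kleiner \cite{BK} proved that every Ahlfors $2$-regular, linearly locally contractible $2$-sphere is a quasisphere, and Rajala \cite{Raj} traced uniformization back to the duality of conjugate moduli. Lohvansuu and Rajala \cite{LR} extended this duality to complete regular spaces with a $1$-Poincar\'e inequality. By \cite{SemCurves}, these include all Ahlfors $n$-regular, linearly locally contractible $n$-spheres. For $n\geq3$, however, some of those are not quasispheres \cite{SemGood}, \cite{HW}, \cite{PV}. A criterion in higher dimensions must therefore be of a different kind, and its proof cannot rely on the measurable Riemann mapping theorem.

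We call a metric space \emph{$\eta$-Euclidean} if it is the image of $\R^n$ under an $\eta$-quasisymmetric map. An \emph{$\eta$-cell} is an $\eta$-quasisymmetric image of the open unit ball of $\R^n$. The other terms are explained in Section \ref{sec:prel}. Our main result is the following characterization.

\begin{theorem}\label{thm:main}
Let $n\geq3$, $n\neq4$. A metric $n$-sphere $X$ is a quasisphere if and only if it is doubling and linearly locally contractible, and there are $\eta$ and $C$ such that
\begin{enumerate}
\item[(T)] every weak tangent of $X$ is $\eta$-Euclidean,
\item[(P)] every ball $B(x,r)$ with $r\leq\diam X$ contains an $\eta$-cell of diameter at least $r/C$.
\end{enumerate}
\end{theorem}

Kinneberg \cite{Kin} proved that weak tangents alone characterize quasicircles among doubling metric circles. Wu \cite{Wu} showed that (T) is not sufficient when $n\geq2$; see also \cite{Li}. Semmes' examples \cite{SemGood} show that (P) is not sufficient. Condition (P) says that $X$ has uniform coordinates outside a porous set. No measure appears in the theorem, and the porous set may have topological dimension $n-1$ and large Hausdorff dimension.

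The proof only uses that $X$ is within a fixed distance of an $\eta$-Euclidean space at all small scales, see Theorem \ref{thm:local}. It therefore applies to spaces whose weak tangents are not known in advance. Say that $X$ is \emph{$\varepsilon$-Reifenberg flat} if there is $r_0>0$ such that $(X,d/r,x)$ is within pointed Gromov--Hausdorff distance $\varepsilon$ of $\R^n$ for all $x\in X$ and $r\leq r_0$.

\begin{corollary}\label{cor:reif}
Let $n\geq3$, $n\neq4$. There is $\varepsilon=\varepsilon(n,C,\eta)>0$ such that every $\varepsilon$-Reifenberg flat metric $n$-sphere that is $C$-doubling, $C$-linearly locally contractible and satisfies \textup{(P)} is a quasisphere.
\end{corollary}

Reifenberg flatness alone gives bi-H\"older coordinates \cite{CC}, \cite{DT}. It does not give quasisymmetric ones, as the product of a flat snowflake curve and $\R^{n-1}$ shows. The earlier criteria for better coordinates that we know of require summable flatness \cite{DT} or additional structure, such as Sobolev coframes \cite{HK}.

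In view of \cite{BK}, one might expect that Ahlfors $n$-regularity, which fails in Wu's examples, could take the place of (P). This is not so.

\begin{theorem}\label{thm:example}
For every $n\geq3$ there is an Ahlfors $n$-regular, linearly locally contractible metric $n$-sphere which is not a quasisphere, although all its weak tangents are uniformly biLipschitz equivalent to $\R^n$.
\end{theorem}

Theorem \ref{thm:main} is not a criterion in terms of moduli, and we do not know whether it holds for $n=4$. The constant $\varepsilon$ comes from compactness and is not explicit.

Section \ref{sec:prel} collects the metric and topological tools. Section \ref{sec:results} states Theorems \ref{thm:porous} and \ref{thm:local} and derives Theorem \ref{thm:main} and Corollary \ref{cor:reif}. Theorem \ref{thm:porous} is our substitute for the measurable Riemann mapping theorem. It is proved in Section \ref{sec:porous}, using Iwaniec's observation \cite{Iwa} that linear dilatation is not rank-one convex. In Section \ref{sec:local} we apply it at a sequence of scales to prove Theorem \ref{thm:local}. The space of Theorem \ref{thm:example} is built in Section \ref{sec:example}.

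\section{Preliminaries}\label{sec:prel}

Throughout, $n\geq3$. We write $B_r$ for the open ball of radius $r$ about $0$ in $\R^n$, and identify $\Rb^n=\R^n\cup\{\infty\}$ with $\Sp^n$. Spaces of maps carry the topology of locally uniform convergence.

\subsection{Metric spaces}
A metric space $X$ is \emph{$C$-doubling} if each ball is covered by $C$ balls of half the radius. It is \emph{$C$-linearly locally contractible}, or \emph{$C$-LLC}, if $B(x,r)$ is contractible in $B(x,Cr)$ whenever $Cr\leq\diam X$. It is \emph{Ahlfors $n$-regular} if it carries a measure with $\mu(B(x,r))\simeq r^n$ for $r\leq\diam X$. A subset is \emph{porous} if, for some $c>0$, every ball of radius $r\leq\diam X$ contains a ball of radius $cr$ that misses it.

Let $X$ be a $C$-LLC metric $n$-sphere, $V\subset\R^n$ bounded and open, and $\psi\colon\overline V\to X$ an embedding. By invariance of domain, for $a\in V$,
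\begin{equation}\label{eq:open}
B(\psi(a),r)\subset\psi(V)\quad\text{if}\quad Cr\leq\dist(\psi(a),\psi(\partial V)).
\end{equation}

\subsection{Quasiconformal mappings}
Quasiconformal embeddings are allowed to reverse orientation. The \emph{normalization} of an embedding $g$ into $\R^n$ is $(g-g(0))/|g(e_1)-g(0)|$. We use the following standard facts, see \cite{Hei} and \cite{Vai}. A quasisymmetric embedding of an open subset of $\R^n$ into $\R^n$ is quasiconformal, and a quasiconformal embedding of a ball into $\R^n$ is quasisymmetric on the concentric ball of half the radius. Both statements are quantitative. For $R>1$, the normalized $K$-quasiconformal embeddings $B_R\to\R^n$ form a compact family.

An embedding $f$ is \emph{weakly quasisymmetric} if, for some $H$,
\[
d(x,y)\leq d(x,z)\quad\text{implies}\quad d(f(x),f(y))\leq Hd(f(x),f(z)).
\]
Such an embedding of a path connected doubling space into $\R^n$ is quasisymmetric \cite[Theorem 10.19]{Hei}.

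\subsection{Weak tangents}
Fix a distance that induces pointed Gromov--Hausdorff convergence of proper spaces. A \emph{weak tangent} of $X$ is a limit of $(X,d/r_j,x_j)$, where $x_j\in X$ and $r_j\to0$. If $X$ is doubling, every such sequence has a convergent subsequence.

Let $\mathcal M_\eta$ be the set of metrics $\rho$ on $\R^n$ such that $\rho(0,e_1)=1$ and $\id\colon\R^n\to(\R^n,\rho)$ is $\eta$-quasisymmetric. This set is compact by the Arzel\`a--Ascoli theorem. Every pointed $\eta$-Euclidean space is isometric to $(\R^n,\rho,0)$ for some $\rho\in\mathcal M_\eta$.

\subsection{Deformation of embeddings}
We need Sullivan's version \cite{Sul} of the theorem of Edwards and Kirby \cite{EK}. A detailed proof is in \cite[Section 3]{TV81}.

\begin{theorem}\label{thm:sullivan}
Let $V\subset\R^n$ be open, $B\subset V$ compact, and let $A,A'\subset\R^n$ be closed with $A\subset\inte A'$. Consider the embeddings $q\colon V\to\R^n$ that are the identity on $A'\cap V$. To each such $q$ in a neighborhood of the inclusion one can assign a homeomorphism $\kappa_q$ of $\R^n$, supported in a fixed compact subset of $V$, with $\kappa_q=q$ on $B$ and $\kappa_q=\id$ on $A$. The assignment is continuous and $\kappa_{\id}=\id$. If $q$ is $K$-quasiconformal, then $\kappa_q$ is quasiconformal with a constant that depends only on $K$ and the given sets.
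\end{theorem}

We use it in the following localized form.

\begin{lemma}\label{lem:cutoff}
There are $\delta_n,C_n>0$ such that, for all small $t>0$, one can continuously assign to every embedding $q\colon B_{7/2}\to\R^n$ with $|q-\id|\leq\delta_nt$ a homeomorphism $\hat q$ of $\R^n$, supported in $B_2$, with $\hat q=q$ on $B_{3/2}$ and $|\hat q-\id|\leq t$. Moreover, if $|a|\leq3$ and $q_j$ converges on $B(a,C_nt)$ to a $K$-quasiconformal embedding, then $\hat q_j$ converges on $B(a,t)$ to a quasiconformal embedding whose constant depends only on $n$ and $K$.
\end{lemma}

\begin{proof}
Take the cubes $Q$ of the lattice $t\Z^n$ that meet $B_{3/2}$. Give them $m=m(n)$ colors so that the cubes $3Q$ of each color are disjoint, and fix $2>b_1>\dots>b_m>1$. Let $q_0=q$. Suppose that $q_{c-1}$ is the identity on $b_{c-1}Q'$ for all $Q'$ of color less than $c$. For each $Q$ of color $c$, apply Theorem \ref{thm:sullivan} to $q_{c-1}$ with $V=\inte 3Q$ and $B=b_cQ$, taking for $A$ and $A'$ the unions of the cubes $b_cQ'$ and $b_{c-1}Q'$. Let $\kappa_c$ be the product of the resulting homeomorphisms, and put $q_c=\kappa_c^{-1}q_{c-1}$. Finally let $\hat q=\kappa_1\cdots\kappa_m$.

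Up to similarity only finitely many configurations of sets occur, so all steps are possible if $\delta_n$ is small. The restriction of $\hat q$ to $B(a,t)$ is computed from the restriction of $q$ to $B(a,C_nt)$ by boundedly many compositions, inversions and applications of Theorem \ref{thm:sullivan}. This gives the last claim.
\end{proof}

\subsection{Smoothing}
Let $n\neq4$. We use two facts from smoothing theory.
\begin{enumerate}
\item[(S1)] If $g$ embeds an open ball $\Omega\subset\R^n$ into $\R^n$, then $g\sigma$ is a smooth embedding for some homeomorphism $\sigma$ of $\Omega$. Here $|\sigma-\id|$ can be made smaller than any given positive continuous function.
\item[(S2)] Let $V\subset\R^n$ be an open cube and $P$ a closed subpolyhedron of $V$ with $V\setminus P$ relatively compact in $V$. The smooth structures on $V$ that are standard near $P$ fall into finitely many classes. Two structures in the same class are diffeomorphic by maps that fix $P$ and are arbitrarily close to the identity.
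\end{enumerate}
For $n\geq5$ these follow from the classification of smoothings, the finiteness of the homotopy groups of $\mathrm{TOP}/\mathrm O$, and the theorem that concordance implies isotopy \cite[Essays IV, V and I]{KS}. For $n=3$ they follow from \cite{Moi} and \cite{Mun}, and there is only one class.

A \emph{Whitney family} in $\Omega$ is a locally finite family $\mathcal W$ of dyadic cubes with disjoint interiors, such that $5Q\subset\Omega$, and the side lengths satisfy $\ell(Q)\leq4\ell(Q')$ whenever $5Q$ meets $5Q'$. Let $\alpha_Q$ be the dilation and translation that takes $Q_0=[-1/2,1/2]^n$ onto $Q$. The next lemma uses Carleson's method of finitely many models \cite{Car}, as developed in \cite{TV81}. For $n=3$ compare \cite{Kii}.

\begin{lemma}\label{lem:smooth}
Let $n\neq4$ and $\gamma>0$, and let $\mathcal Q$ be a compact family of embeddings $5Q_0\to\R^n$. There are $\delta>0$ and $K$ with the following property. Let $g$ embed an open ball $\Omega$ into $\R^n$, and let $\mathcal W$ be a nonempty Whitney family in $\Omega$. Suppose that the normalization of $g\alpha_Q$ is within $\delta$ of $\mathcal Q$ for each $Q\in\mathcal W$. Then there is a homeomorphism $\sigma$ of $\Omega$ with
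\[
|\sigma(a)-a|\leq\gamma\min\Big\{\dist(a,\partial\Omega),\ \sup_{Q\in\mathcal W}\ell(Q)\Big\},
\]
such that $g\sigma$ is a smooth embedding with dilatation at most $K$ on $\bigcup\mathcal W$.
\end{lemma}

\begin{proof}
By (S1) we may assume that $g$ is smooth. For each $Q$ fix a map $\beta_Q(y)=2^ky+z$, with $k\in\Z$ and $z\in\Z^n$, such that $g_Q=\beta_Qg\alpha_Q$ satisfies $g_Q(0)\in[0,1]^n$ and $1\leq|g_Q(e_1)-g_Q(0)|<2$. After enlarging $\mathcal Q$, each $g_Q$ is within $2\delta$ of $\mathcal Q$. If $\delta$ is small and $3Q$ meets $3Q'$, then $\beta_{Q'}\beta_Q^{-1}$ lies in a finite set that depends only on $\mathcal Q$.

Give the cubes $m=m(n)$ colors so that the cubes $5Q$ of each color are disjoint, and fix $2>b_0>\dots>b_m>1$. We precompose $g$ with small diffeomorphisms, one color at a time. After step $c$, every $g_Q$ will be within $\delta_c$ of $\mathcal Q$, and for $Q$ of color at most $c$ the restriction of $g_Q$ to $b_cQ_0$ will belong to a finite list independent of $g$ and $\mathcal W$.

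Let $Q$ have color $c+1$. Use $\alpha_Q$ to identify $Q$ with $Q_0$, and let $V=\inte 3Q_0$. Write $A(b)$ for the union of the cubes $bQ'$, where $Q'$ has color at most $c$ and $3Q'$ meets $3Q$. Fix $b_c>b'>b''>b_{c+1}$. There are finitely many possibilities for $A(b_c)$ and for the restriction of $g_Q$ to $A(b_c)\cap V$. Sort all possible maps $g_Q$ into finitely many groups, according to these data and to a nearest element of a finite $\delta_c$-net in $\mathcal Q$.

Fix a member $p_*$ of a group. For any member $p$, the map $p^{-1}p_*$ is close to the inclusion on $V$ and is the identity on $A(b_c)\cap V$. Theorem \ref{thm:sullivan} gives a homeomorphism $\kappa_p$, close to the identity, with $p\kappa_p=p_*$ on $b'Q_0$ and $\kappa_p=\id$ on $A(b')$. The smooth structure pulled back by $p\kappa_p$ is thus standard near a fixed polyhedron $P$, consisting of $b''Q_0$, $A(b'')\cap V$ and a collar of $\partial V$. Subdivide the group according to the classes in (S2), and choose a representative in each part.

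If $p_1$ represents the part containing $p$, there is a small homeomorphism $\mu$, fixing $P$, such that $(p\kappa_p)\mu(p_1\kappa_{p_1})^{-1}$ is a diffeomorphism. Then $\theta=\kappa_p\mu\kappa_{p_1}^{-1}$ is a diffeomorphism close to the identity. It has compact support in $V$ and fixes $A(b_{c+1})$. Moreover
\[
p\theta=p_*\kappa_{p_1}^{-1}=p_1\quad\text{on }\kappa_{p_1}(b''Q_0)\supset b_{c+1}Q_0 .
\]
Precomposing with these maps $\theta$ completes the step.

The closeness required at each step depends on $\mathcal Q$ and the configurations of cubes, but not on the lists. We can therefore choose $\delta_m,\dots,\delta_0,\delta$ in this order. At the end only finitely many smooth embeddings occur on the cubes, up to similarities, and this bounds the dilatation.
\end{proof}

Take for $\mathcal Q$ the restrictions of the normalized $K$-quasiconformal embeddings of $\inte6Q_0$, and use small cubes of equal size. This gives the following.

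\begin{corollary}\label{cor:smooth}
Let $n\neq4$. Suppose that an embedding $g$ of an open ball $\Omega$ into $\R^n$ is $K$-quasiconformal near a compact set $F\subset\Omega$. Then there are homeomorphisms $\sigma$ of $\Omega$, arbitrarily close to the identity, such that $g\sigma$ is a smooth embedding whose dilatation on $F$ is bounded in terms of $n$ and $K$.
\end{corollary}

\subsection{Approximation by homeomorphisms}
A map $a\colon X\to\Sp^n$ is a \emph{$\beta$-equivalence} if it has a homotopy inverse such that the tracks of both homotopies, measured in $\Sp^n$, have diameter less than $\beta$. Let $n\neq4$. For every $\alpha>0$ there is $\beta>0$ such that every $\beta$-equivalence from a topological $n$-sphere to $\Sp^n$ is $\alpha$-close to a homeomorphism. This is due to Chapman and Ferry \cite{CF} for $n\geq5$ and to Jakobsche \cite{Jak} for $n=3$.

\begin{lemma}\label{lem:charts}
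Let $n\neq4$. Suppose that pointed $C$-LLC metric $n$-spheres $(X_j,x_j)$ converge to $(\R^n,\rho,0)$, where $\rho\in\mathcal M_\eta$. Then there are homeomorphisms $\psi_j\colon\Rb^n\to X_j$ such that $\psi_j(0)=x_j$ and $d(\psi_j(y),\psi_j(z))\to\rho(y,z)$ locally uniformly on $\R^n\times\R^n$.
\end{lemma}

\begin{proof}
The spaces are $n$-dimensional and uniformly locally contractible. As in \cite{Pet}, the convergence is therefore realized by continuous maps $a_j$ into $\R^n$ and $b_j$ into $X_j$, defined on balls whose radii tend to infinity. On bounded sets, $a_jb_j$ and $b_ja_j$ are homotopic to the inclusions with tracks whose diameters tend to zero. Fix a large $R$, let $j$ be large, and drop the index. Put $G_t=\{|a|<t\}$ and $Y_t=X\setminus G_t$.

We claim that $Y_{4R}$ is contractible in $Y_R$. The component $G$ of $x$ in $G_{2R}$ contains $G_{3R/2}$. By general position, $a\colon\partial G\to\partial B_{2R}$ extends over all but finitely many points of $G$. Enclosing these points and $x$ in a topological ball in $G$, we obtain an extension $a'\colon\overline G\setminus\{x\}\to\partial B_{2R}$. Define a map $X\setminus\{x\}\to Y_R$ to be $ba'$ on $G\setminus\{x\}$, $ba$ on $G_{3R}\setminus G$, and the identity on $Y_{4R}$, using the small homotopy in between. Since $X\setminus\{x\}$ is contractible, the claim follows.

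Extend $a|_{G_{5R}}$ to a map $\hat a\colon X\to\Rb^n$ that sends $Y_{5R}$ into $\Rb^n\setminus B_{5R}$. By the claim, $b|_{B_{5R}}$ extends to a map $\hat b\colon\Rb^n\to X$ that sends $\Rb^n\setminus B_{5R}$ into $Y_R$. Then $\hat a\hat b$ is close to the identity in the spherical metric. The claim with $R/4$ in place of $R$ and the homotopy extension theorem show that the small homotopy from $\hat b\hat a$ to the identity on $\overline{G_{5R}}$ extends over $Y_{5R}$ with values in $Y_{R/5}$. Hence $\hat a$ is a $\beta$-equivalence, where $\beta$ is small if $R$ and then $j$ are large.

Let $R\to\infty$ slowly with $j$, and approximate $\hat a$ by a homeomorphism. Its inverse, precomposed with a small translation, is the required $\psi_j$.
\end{proof}

\section{Main results}\label{sec:results}

We measure the distortion of an invertible $n\times n$ matrix $A$ by
\[
\Le(A)=\log\big(|A|^2|A^{-1}|^2\big),
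\]
where $|\cdot|$ is the Hilbert--Schmidt norm. A bound for $\Le$ is equivalent to a bound for any of the usual dilatations. Our first result says that any amount of distortion can be removed from a porous set, up to a dimensional constant. It holds also for $n=4$.

\begin{theorem}\label{thm:porous}
There is a constant $L_n$, depending only on $n$, with the following property. Let $\Omega\subset\R^n$ be open and $p\colon\Omega\to\R^n$ a smooth embedding. Let $Z\subset\R^n$ be closed and porous, and let $F\subset\Omega$ be compact. Then there are diffeomorphisms $\phi$, compactly supported in $\Omega$ and arbitrarily close to the identity in the uniform norm, such that
\[
\Le(D(p\phi))\leq L_n+1\ \text{ on }Z\cap F,\qquad \Le(D(p\phi))\leq\Le(Dp)+1\ \text{ on }Z\cap\Omega.
\]
\end{theorem}

\begin{theorem}\label{thm:local}
Let $n\neq4$. For all $C$ and $\eta$ there is $\varepsilon=\varepsilon(n,C,\eta)>0$ with the following property. Let $X$ be a $C$-doubling, $C$-LLC metric $n$-sphere that satisfies \textup{(P)}. Suppose that, for some $r_0>0$, each of the spaces $(X,d/r,x)$ with $x\in X$ and $r\leq r_0$ is within $\varepsilon$ of an $\eta$-Euclidean space. Then every point of $X$ has a neighborhood that is quasisymmetric to an open subset of $\R^n$.
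\end{theorem}

Sections \ref{sec:porous} and \ref{sec:local} contain the proofs. We first deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:reif}]
The doubling and LLC properties and (P) are quasisymmetrically invariant, with a change of constants. If $h\colon\Sp^n\to X$ is $\eta$-quasisymmetric, then rescalings of $h$ converge along subsequences to $\eta$-quasisymmetric maps from $\R^n$ onto the weak tangents of $X$. Thus the conditions in Theorem \ref{thm:main} are necessary.

Conversely, doubling and (T) imply the hypothesis of Theorem \ref{thm:local} for every $\varepsilon>0$. In Corollary \ref{cor:reif} that hypothesis is given, since we may assume $\eta(t)\geq t$. In both cases we obtain an atlas of quasisymmetric charts, and hence a quasiconformal structure on $X$. Homeomorphic quasiconformal manifolds of dimension $n\neq4$ are locally quasiconformally homeomorphic \cite{Sul}, \cite{TV81}. So there is a locally quasisymmetric homeomorphism $\Sp^n\to X$. Since $\Sp^n$ is compact and connected, it is quasisymmetric \cite[Theorem 2.23]{TV80}.
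\end{proof}

\section{Proof of Theorem \ref{thm:porous}}\label{sec:porous}

For an invertible matrix $A$ put
\[
a=\frac{A^{\mathsf T}A}{|A|^2},\qquad b=\frac{(A^{\mathsf T}A)^{-1}}{|A^{-1}|^2},\qquad T=T(A)=a-b.
\]
Direct differentiation gives
\begin{equation}\label{eq:first}
\Le(A(I+B))=\Le(A)+2\tr(TB)+O(|B|^2).
\end{equation}
Where $T$ is invertible, we decrease $\Le$ on $Z$ to first order, at the expense of the complement of $Z$. This can be impossible where $T$ is singular, for instance when $Z$ contains a hyperplane whose normal lies in the kernel of $T$. At those matrices, however, $\Le$ is strictly concave in a rank-one direction. This is a form of the phenomenon found by Iwaniec \cite{Iwa} for linear dilatation; see also \cite{HM}.

\begin{lemma}\label{lem:concave}
There is $L_n>0$ such that if $\Le(A)\geq L_n$ and $T(A)$ is singular, then there are $u,\xi\in\R^n$ with $T\xi\neq0$, $u\cdot T\xi=0$ and
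\[
\frac{d^2}{ds^2}\bigg|_{s=0}\Le\big(A(I+s\,u\xi^{\mathsf T})\big)<0.
\]
\end{lemma}

\begin{proof}
With $s'=s/(1+s\,u\cdot\xi)$ we have $(I+su\xi^{\mathsf T})^{-1}=I-s'u\xi^{\mathsf T}$. Hence $\Le(A(I+su\xi^{\mathsf T}))-\Le(A)$ equals
\[
\log\big(1+2s\,u\cdot a\xi+s^2(u\cdot au)|\xi|^2\big)+\log\big(1-2s'u\cdot b\xi+s'^2|u|^2(\xi\cdot b\xi)\big).
\]
If $u\cdot a\xi=u\cdot b\xi=m$, this is $qs^2+O(s^3)$, where
\[
q=(u\cdot au)|\xi|^2+|u|^2(\xi\cdot b\xi)+2m\,u\cdot\xi-4m^2 .
\]

Choose an orthonormal basis $e_1,\dots,e_n$ in which $a$ and $b$ are diagonal, with $a_1\geq\dots\geq a_n$. Put $\theta=e^{-\Le(A)/2}$. Both matrices have trace one, and $a_kb_k=\theta^2$ for all $k$. Thus $a_1,b_n\geq1/n$ and $a_n,b_1\leq n\theta^2$. Since $T$ is singular, $a_i=b_i=\theta$ for some $i$, and $1<i<n$ when $\theta$ is small. Let $M=3n$, $\alpha=1/(a_1-b_1)$, $\beta=1/(b_n-a_n)$, and
\[
u=M^{-1}e_1+Me_i+M\beta e_n,\qquad \xi=M\alpha e_1-e_i+M^{-1}e_n .
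\]
Then $u\cdot T\xi=1+0-1=0$ and $T\xi\neq0$. As $\theta\to0$ we have, uniformly in $A$, that $m=1+o(1)$, $\alpha,\beta\leq n+o(1)$, and
\[
(u\cdot au)|\xi|^2+|u|^2(\xi\cdot b\xi)\leq\alpha+\beta+2+o(1).
\]
Since $u\cdot\xi=\alpha+\beta-M$, it follows that
\[
q\leq3(\alpha+\beta)-2M-2+o(1)\leq-2+o(1).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:step}
Let $Z\subset\R^n$ be closed and porous, and let $\Le(A_0)\geq L_n$. There are an open cone $\mathcal U$ of matrices containing $A_0$ and constants $t_0,C>0$ with the following property. Let $p$ be a smooth embedding, and let $\chi\colon\R^n\to[0,1]$ be smooth with compact support in $\{Dp\in\mathcal U\}$. Given $t\leq t_0$ and $\gamma>0$, there is a diffeomorphism $\phi$, supported in the support of $\chi$, such that $|\phi-\id|\leq\gamma$,
\[
|(Dp)^{-1}D(p\phi)-I|\leq C\sqrt t,
\]
and $\Le(D(p\phi))\leq\Le(Dp)-t\chi^2+\gamma$ on $Z$.
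\end{lemma}

\begin{proof}
We take $\phi=\id+v$, where $v$ depends on a small parameter $r$, tends to zero uniformly as $r\to0$, and satisfies $|Dv|\leq C\sqrt t<1$. Then $\phi$ is a diffeomorphism and
\[
D(p\phi)=Dp\,(I+Dv+o(1))\qquad\text{as }r\to0 .
\]
Below, functions of a matrix are evaluated at $Dp(x)$.

Suppose first that $T(A_0)$ is invertible, and choose $\mathcal U$ so that $T^{-1}$ is bounded on it. Let $(\beta_i)$ be a standard partition of unity at scale $r$, with $\beta_i$ centered at $x_i\in r\Z^n$. By porosity, $B(x_i,r)\setminus Z$ contains a ball of radius $cr$. Let $\beta_i'$ be a standard bump function in this ball with the same integral as $\beta_i$. Integrating one variable at a time, we find a smooth vector field $w_i$, supported in $B(x_i,Cr)$, with
\[
\dv w_i=\beta_i-\beta_i',\qquad|w_i|\leq Cr,\qquad|Dw_i|\leq C .
\]
The sum $w=\sum_iw_i$ satisfies bounds of the same form, and $\dv w=1$ on $Z$. Put
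\[
v=-t\chi^2T^{-1}w .
\]
Then $Dv=-t\chi^2T^{-1}Dw+o(1)$. By \eqref{eq:first}, the change in $\Le$ on $Z$ is $-2t\chi^2+O(t^2\chi^4)+o(1)$.

Suppose next that $T(A_0)$ is singular. Take $u_0$ and $\xi$ from Lemma \ref{lem:concave}. For $A$ near $A_0$ let $w=T\xi/|T\xi|^2$, and let $u$ be a multiple of the projection of $u_0$ to $(T\xi)^\perp$. We choose the multiple smoothly, so that
\[
\Le\big(A(I+su\xi^{\mathsf T})\big)=\Le(A)-4s^2+O(s^3).
\]
Both $u$ and $w$ are invariant under scaling of $A$, and they are bounded on a small cone $\mathcal U$. With $\vartheta=\xi\cdot x/r$, put
\[
v=r\sqrt t\,\chi\,u\sin\vartheta+\tfrac12rt\chi^2w\sin2\vartheta .
\]
Then
\[
Dv=\big(\sqrt t\,\chi\,u\cos\vartheta+t\chi^2w\cos2\vartheta\big)\xi^{\mathsf T}+o(1).
\]
Since $w\cdot T\xi=1$, the change in $\Le$ at every point is
\[
t\chi^2(-4\cos^2\vartheta+2\cos2\vartheta)+O(t^{3/2}\chi^3)+o(1),
\]
and the expression in parentheses equals $-2$.

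In both cases the constant in the $O$-term is independent of $p$ and $\chi$. We finish by choosing $t_0$ small, and then $r$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:porous}]
Choose $L^*\geq L_n$ with $\Le(Dp)+1\leq L^*$ on $F$. Cover the compact set
\[
\{A:|A|=1,\ L_n\leq\Le(A)\leq L^*\}
\]
by compact sets $\mathcal S_1,\dots,\mathcal S_N$, each contained in a cone $\mathcal U_i$ from Lemma \ref{lem:step}. Fix $t$ admissible for all these cones. Take it so small that a matrix in $\mathcal S_i$ stays in $\mathcal U_i$ when it is multiplied on the right by at most $N$ matrices within $C\sqrt t$ of $I$.

A \emph{round} consists of the following. For the current map $p$, let $F_i$ be the compact set of points in $Z\cap F$ where $Dp/|Dp|\in\mathcal S_i$. Then apply Lemma \ref{lem:step} for $i=1,\dots,N$ in turn, each time replacing $p$ by $p\phi$, with a function $\chi$ that equals one on $F_i$. The choice of $t$ guarantees that such a function exists.

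Perform more than $L^*/t$ rounds, with errors $\gamma$ whose sum is less than one and as small as we wish. On $Z$, the total of all increases of $\Le$ is less than one. At a point of $Z\cap F$, each round that starts with $\Le\geq L_n$ decreases $\Le$ by $t$, up to these errors. Since $\Le\geq0$, some round starts with $\Le<L_n$ at that point. The final value there is at most $L_n+1$.
\end{proof}

\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

In this section $n\neq4$. We construct the chart by successive corrections at scales $1,\lambda,\lambda^2,\dots$ near a porous set. The next proposition is the local step. Its constant $K'$ does not depend on the embedding being corrected, and this is what keeps the distortion from accumulating.

\begin{proposition}\label{prop:local}
For every $K$ there is $K'(K)\geq K$, depending only on $n$ and $K$, with the following property. Let $e\colon\overline B_4\to\R^n$ be an embedding, and let $A\subset Z\subset\overline B_3$ be compact sets with $Z$ porous. Suppose that $e$ is $K$-quasiconformal on an open set $U$ with $A\subset U\subset B_4$, and let $\gamma>0$.

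Then there are a closed neighborhood $\mathcal N$ of $e$ in the space of embeddings, an open set $W\supset A\cup(Z\cap\overline B_1)$, and homeomorphisms $\sigma_g$ of $\R^n$ that depend continuously on $g\in\mathcal N$, are supported in $B_2$, and satisfy $|\sigma_g-\id|\leq\gamma$. If $g_j\in\mathcal N$ converges on $U$ to a $K$-quasiconformal embedding, then $g_j\sigma_{g_j}$ converges on $W$ to a $K'(K)$-quasiconformal embedding.
\end{proposition}

\begin{proof}
Choose a small $t<\gamma/2$ such that the closed $(C_n+2)t$-neighborhood $F$ of $A$ lies in $U$. Corollary \ref{cor:smooth} gives a smooth embedding $p$ of $B_4$ with $|e^{-1}p-\id|\leq\delta_nt/2$, whose dilatation on $F$ is bounded in terms of $n$ and $K$. If $\mathcal N$ is small, then Lemma \ref{lem:cutoff} applies to $q_g=g^{-1}p$ for all $g\in\mathcal N$. Apply Theorem \ref{thm:porous} to $p$, with the open set $B_{3/2}$ and the compact set $\overline B_1$, to get $\phi$ with $|\phi-\id|\leq\gamma/2$. Put $\sigma_g=\hat q_g\phi$.

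On $B_{3/2}$ we have $g\sigma_g=p\phi$. This map does not depend on $g$. Near each point of $B_{3/2}$ that lies in $A\cup(Z\cap\overline B_1)$, its dilatation is bounded in terms of $n$ and $K$. Outside the support of $\phi$ we have $g\sigma_g=g\hat q_g$. If $g_j$ converges as stated and $a\in A$, then $q_{g_j}$ converges on $B(a,C_nt)$ to a quasiconformal embedding with a controlled constant. By Lemma \ref{lem:cutoff}, so does $g_j\hat q_{g_j}$ on $B(a,t)$. These two kinds of neighborhoods make up $W$.
\end{proof}

Suppose now that Theorem \ref{thm:local} fails for some $n$, $C$ and $\eta$, which we call the data. Then there are spheres $X_j$ that satisfy its hypotheses with $\varepsilon=1/j$, and points $o_j\in X_j$ that have no quasisymmetrically Euclidean neighborhood. After rescaling, $r_0=1$ and $\diam X_j\geq j$. We will construct such a neighborhood for large $j$. All constants below are independent of $j$, and we often drop this index. Sequences may be indexed by any infinite set of $j$'s. A sequence \emph{subconverges} if each of its subsequences has a convergent subsequence.

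By the greedy selection used in the $5r$-covering theorem, there is a disjoint family of $\eta$-cells in $X$ such that every $\eta$-cell meets a selected one of at least half its diameter. Call the selected cells \emph{holes}, and let $E_0$ be the complement of their union. If a hole has diameter at least $r$, then every ball of radius $r$ centered in it contains the image of a round ball with diameter comparable to $r$. Together with (P) and \eqref{eq:open}, this shows that $E_0$ is porous, with a constant depending only on the data. Clearly $o\in E_0$. Put
\[
E=E_0\cap\overline B(o,1).
\]

For $x\in X_j$ and $s\leq1$, choose a homeomorphism $\psi_{x,s}\colon\Rb^n\to X_j$ with $\psi_{x,s}(0)=x$ for which the metric $d(\psi_{x,s}(a),\psi_{x,s}(b))/s$ is as close to $\mathcal M_\eta$ as possible, up to an error $1/j$. By Lemma \ref{lem:charts}, along any sequence $(x_j,s_j)$ these metrics subconverge to elements of $\mathcal M_\eta$. Using \eqref{eq:open}, we find $\Lambda\geq1$, depending only on the data, such that for large $j$
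\begin{equation}\label{eq:Lambda}
B(x,s/\Lambda)\subset\psi_{x,s}(B_1)\subset\psi_{x,s}(B_6)\subset B(x,\Lambda s).
\end{equation}
If $s_j/t_j$, $t_j/s_j$ and $d(x_j,y_j)/s_j$ are bounded, then $\psi_{y_j,t_j}^{-1}\psi_{x_j,s_j}$ subconverges to similarities between two metrics in $\mathcal M_\eta$. These limits are $K_0$-quasiconformal, where $K_0=K_0(n,\eta)$.

For each $s\leq1$ fix a maximal $s/\Lambda$-separated subset of $E$. Give its points $m$ colors, so that the balls $B(x,2\Lambda s)$ of each color are disjoint. By doubling, $m$ depends only on the data. So do the numbers
\[
K_{c+1}=K_0\,K'(K_0K_c),\qquad c=0,\dots,m-1 .
\]
Let $\mathcal E$ be the compact family of restrictions to $\overline B_5$ of the normalized $K_0K_m$-quasiconformal embeddings of $B_6$.

We consider homeomorphisms $f\colon X\to\Rb^n$ that are finite on $B(o,3\Lambda)$. Let $\Delta(f,s)$ be the supremum, over $x\in E$, of the uniform distance from the normalization of $f\psi_{x,s}$ on $\overline B_5$ to $\mathcal E$. Given scales $s_j$, we use two further notions.

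The sequence $(f_j)$ is \emph{$(K,\tau)$-regular} on sets $A_j$ if, for all $y_j\in A_j$, the maps $f_j\psi_{y_j,s_j}$, followed by suitable similarities, subconverge on $B_\tau$ to $K$-quasiconformal embeddings.

A sequence of homeomorphisms $\sigma_j$ of $X_j$ is \emph{tame} if, for all sequences of points,
\[
d(y_j,z_j)=o(s_j)\quad\Longleftrightarrow\quad d(\sigma_j(y_j),\sigma_j(z_j))=o(s_j).
\]

\begin{lemma}\label{lem:pass}
For every small $\gamma>0$ there is $\tau>0$ with the following property. For large $j$, one can assign to some of the pairs $(f,s)$ a homeomorphism $\sigma$ of $X_j$ that is supported in $\bigcup_{x\in E}\psi_{x,s}(B_2)$ and moves points by at most $\gamma s$, so that for every sequence $(f_j,s_j)$:
\begin{enumerate}
\item[(i)] if $\Delta(f_j,s_j)\to0$, then $\sigma_j$ is defined for large $j$, and $(\sigma_j)$ is tame;
\item[(ii)] if all $\sigma_j$ are defined, then $(f_j\sigma_j)$ is $(K_m,\tau)$-regular on $E$.
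\end{enumerate}
\end{lemma}

Note that (ii) does not assume $\Delta(f_j,s_j)\to0$. This is what allows us to iterate.

\begin{proof}
Write $\psi_x=\psi_{x,s}$. We take $\gamma$ so small that the $\gamma s$-neighborhood of $\psi_x(\overline B_4)$ lies in $\psi_x(B_5)$ for large $j$. Let $A_c$ be the union of the sets $E\cap\psi_x(\overline B_1)$ over the net points $x$ of color at most $c$. Then $A_0=\emptyset$ and $A_m=E$.

By induction on $c$ we construct an assignment $\sigma^c$ that moves points by at most $c\gamma s/m$, satisfies (i), and satisfies (ii) with $K_c$, some $\tau_c>0$, and $A_c$ in place of $K_m$, $\tau$ and $E$. We start with $\sigma^0=\id$.

Suppose that $\sigma^c$ has been constructed. To a net point $x$ of color $c+1$ we attach the \emph{configuration} $(g,A',Z')$, where $g$ is the normalization of $f\sigma^c\psi_x$ on $\overline B_4$, and
\[
A'=\psi_x^{-1}(A_c)\cap\overline B_3,\qquad Z'=\psi_x^{-1}(E)\cap\overline B_3 .
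\]
Compact sets carry the Hausdorff topology. If $\Delta(f_j,s_j)\to0$, then by (i) any sequence of configurations subconverges, and the limit maps are embeddings. By a diagonal argument, the set $\mathcal C$ of all limits obtained from all such sequences is compact.

Choose $\varrho\in(0,1)$ such that $\psi_x(B(a,2\varrho))\subset\psi_y(B_{\tau_c/2})$ whenever $|a|\leq3$, $y=\psi_x(a)$ and $j$ is large. Let $(e,A,Z)\in\mathcal C$. Then $Z$ is porous, because $E$ is uniformly porous and the limit metrics lie in $\mathcal M_\eta$. By (ii), $e$ is $K_0K_c$-quasiconformal on the open $\varrho/2$-neighborhood $U$ of $A$. Apply Proposition \ref{prop:local}, with a displacement so small that $\psi_x\sigma_g\psi_x^{-1}$ moves points by at most $\gamma s/m$ for large $j$. Choose a neighborhood $\mathcal O$ of $(e,A,Z)$ in which every $(g,A',Z')$ has the following properties:
\begin{itemize}
\item $g\in\mathcal N$, and $|g-e|\leq\frac14\min_{|a|\leq3}\diam e(B(a,\varrho))$;
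\item $A'$ is within Hausdorff distance $\varrho/4$ of $A$;
\item $A'\cup(Z'\cap\overline B_1)$ lies in a fixed compact subset of $W$.
\end{itemize}
Cover $\mathcal C$ by the interiors of finitely many such neighborhoods.

We define $\sigma^{c+1}$ when $\sigma^c$ is defined and every configuration of color $c+1$ lies in one of these neighborhoods. For each configuration use the first neighborhood that contains it, and set
\[
\sigma^{c+1}=\sigma^c\circ\prod_x\psi_x\sigma_g\psi_x^{-1} .
\]
The factors in the product have disjoint supports. If $\Delta(f_j,s_j)\to0$, the configurations approach $\mathcal C$ uniformly, so $\sigma_j^{c+1}$ is defined for large $j$. The maps $\sigma_g$ then subconverge to homeomorphisms, by continuity. This proves (i).

For (ii), let $y_j\in A_{c+1}$. If $y_j$ lies in no set $\psi_x(\overline B_3)$ of color $c+1$, then $y_j\in A_c$, and nothing has changed on the image under $\psi_{y_j}$ of a fixed ball about $0$. Otherwise we pass to a subsequence along which $y_j\in\psi_{x_j}(\overline B_3)$ and the configurations $(g_j,A_j',Z_j')$ of $x_j$ use the same $\mathcal O$.

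By (ii) for $c$, the maps $g_j$, followed by suitable similarities, subconverge to $K_0K_c$-quasiconformal embeddings on balls of radius $2\varrho$ centered in $A_j'$. By the first property of $\mathcal O$, these similarities stay in a compact set and can be omitted. By the second, $g_j$ subconverges on $U$. The limits are local homeomorphisms and limits of embeddings, so they are embeddings by degree theory. Proposition \ref{prop:local} now shows that $g_j\sigma_{g_j}$ subconverges on $W$ to $K'(K_0K_c)$-quasiconformal embeddings. By the third property, $W$ contains a ball of fixed radius about $\psi_{x_j}^{-1}(y_j)$. Changing to the chart $\psi_{y_j}$ costs a factor $K_0$. There are only finitely many $\mathcal O$, so (ii) holds with some $\tau_{c+1}>0$.
\end{proof}

We now iterate Lemma \ref{lem:pass}. Choose $\varrho_0>0$ such that $\diam g(B_{\varrho_0})\leq\frac14\diam g(B_5)$ for all $g\in\mathcal E$. Fix a small $\gamma\leq1/(8\Lambda)$ such that $B(x,2\gamma s)\subset\psi_{x,s}(B_{\varrho_0})$ for large $j$, and take the corresponding $\tau$. Then fix $\lambda\leq\gamma/\Lambda$ such that $\psi_{x,\lambda s}(B_6)\subset\psi_{x,s}(B_{\tau/2})$ for large $j$.

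Let $f^0=\psi_{o,1}^{-1}$. Let $\delta_j$ be the supremum of $\Delta(f^0,1)$ and of the numbers $\Delta(f\s igma,\lambda s)$, over all pairs $(f,s)$ on $X_j$ for which $\sigma$ is defined. By (ii) and the convergence of the transition maps, $\delta_j\to0$. By (i), when $j$ is large, $\sigma$ is defined for every pair with $\Delta(f,s)\leq\delta_j$. For such $j$ we thus obtain an infinite sequence
\[
f^{k+1}=f^k\sigma_k,\qquad \Delta(f^k,\lambda^k)\leq\delta_j,
\]
where $\sigma_k$ now denotes the homeomorphism assigned to $(f^k,\lambda^k)$.

For $x\in E$ put $D_k(x)=\diam f^k(\psi_{x,\lambda^k}(B_5))$. By \eqref{eq:Lambda}, the map $\sigma_k$ sends $\psi_{x,\lambda^{k+1}}(B_5)$ into $B(x,2\gamma\lambda^k)$. Hence, for large $j$,
\begin{equation}\label{eq:decay}
D_{k+1}(x)\leq\tfrac12D_k(x).
\end{equation}
If $\sigma_k$ moves $y$, then there is $x'\in E$ with
\begin{equation}\label{eq:cauchy}
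d(x',y)\leq\Lambda\lambda^k,\qquad|f^{k+1}(y)-f^k(y)|\leq D_k(x').
\end{equation}
So $f^k$ converges uniformly. The inverses also converge uniformly, because $\sigma_k$ moves points by at most $\gamma\lambda^k$. The limit $f=f_j\colon X_j\to\Rb^n$ is therefore a homeomorphism.

\begin{lemma}\label{lem:tame}
Let $x_j\in E$, $r_j\leq1/(2\Lambda)$ and $y_j,z_j\in B(x_j,r_j)$. Then $d(y_j,z_j)=o(r_j)$ if and only if
\[
|f_j(y_j)-f_j(z_j)|=o\big(\diam f_j(B(x_j,r_j))\big).
\]
\end{lemma}

\begin{proof}
The property passes to smaller balls of comparable radius, since $X$ is connected. We may thus assume that $r=\lambda^k/(2\Lambda)$ with $k=k_j$. For each $l\geq0$ we have $f=f^{k+l}\circ h_l$, where $h_l$ moves points by at most $2\gamma\lambda^{k+l}\leq\lambda^lr/2$. In particular $\diam f(B(x,r))\leq D_k(x)$, and it suffices to prove the equivalence with $o(D_k(x))$ on the right.

Fix $l$. Since $\delta_j\to0$, Lemma \ref{lem:pass} (i) shows that each of $\sigma_k,\dots,\sigma_{k+l-1}$ is tame as $j\to\infty$. Also $\Delta(f^k,\lambda^k)\to0$. The desired equivalence therefore holds for $f^{k+l}$ on $B(x,3r/2)$.

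Suppose that $d(y,z)\geq\alpha r$ along a subsequence. Choose $l$ with $\lambda^l\leq\alpha/2$. Then $d(h_l(y),h_l(z))\geq\alpha r/2$, so $|f(y)-f(z)|$ is not $o(D_k(x))$.

For the converse, note that $D_k(x')\leq C'D_k(x)$ for $x'\in E\cap B(x,3r/2)$, with a uniform constant $C'$. Indeed, both charts cover $B(x',r/2)$, and $\mathcal E$ is compact. Now \eqref{eq:decay} and \eqref{eq:cauchy} give
\[
|f-f^{k+l}|\leq2^{1-l}C'D_k(x)\quad\text{on }B(x,r)
\]
for $l\geq1$. Let $j\to\infty$ and then $l\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
It remains to correct $f$ inside the holes. Let $\zeta\colon B_1\to X$ be an $\eta$-quasisymmetric parametrization of a hole. It extends to the closed ball, and $\zeta(\partial B_1)\subset E_0$. Fix a Whitney family that covers $B_1$ and has $\ell(Q)\simeq\dist(Q,\partial B_1)$. By quasisymmetry and \eqref{eq:open}, $\diam\zeta(5Q)$ is comparable to $\dist(\zeta(Q),E_0)$.

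Keep the cubes for which $\zeta(Q)$ meets $B(o,c_0)$. If $c_0$ is small in terms of the data, each such $\zeta(5Q)$ lies in a ball that is centered in $E$ and has radius comparable to $\diam\zeta(Q)$ and at most $1/(2\Lambda)$. By Lemma \ref{lem:tame} and the Arzel\`a--Ascoli argument, along any sequence of holes and kept cubes the normalizations of $f_j\zeta\alpha_Q$ subconverge on $5Q_0$ to embeddings. The limits form a compact family $\mathcal Q$.

Given $\gamma_1>0$, Lemma \ref{lem:smooth} therefore applies in all holes with kept cubes once $j$ is large. If such a hole contains $f^{-1}(\infty)$, we use (S1) there with target $\Rb^n$, after a M\"obius change of coordinates; the remaining steps of that lemma take place in the cubes $5Q$, where $f\zeta$ is finite. We obtain a homeomorphism $\sigma$ of $X$ with
\begin{equation}\label{eq:move}
d(\sigma(y),y)\leq\gamma_1\dist(y,E_0),
\end{equation}
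such that, with $F=f\sigma$, the maps $F\zeta$ are $K$-quasiconformal on $\zeta^{-1}(B(o,c_0))$. Here $K$ depends neither on the hole nor on $j$.

We claim that $F_j$ is weakly quasisymmetric on $B(o,c_2)$ for large $j$, if $c_2$ is small. Otherwise there are points $x,y,z\in B(o,c_2)$, depending on $j$, with $d(x,y)\leq d(x,z)=r$ and
\begin{equation}\label{eq:ratio}
\frac{|F(x)-F(y)|}{|F(x)-F(z)|}\to\infty .
\end{equation}
Note that $\dist(x,E_0)=\dist(x,E)$. There is $c_1>0$, depending only on the data, with the following property. If $r\leq c_1\dist(x,E)$, then $x,y,z$ lie in the $\zeta$-image of the inner half of a ball on which $F\zeta$ is $K$-quasiconformal. In this case the ratio in \eqref{eq:ratio} is bounded.

Assume then that $r>c_1\dist(x,E)$, and take $\gamma_1$ with $\gamma_1(1+1/c_1)\leq1/4$. By \eqref{eq:move}, the points $\sigma(x),\sigma(y),\sigma(z)$ lie in a ball of radius $(2+1/c_1)r$ centered in $E$, and $d(\sigma(x),\sigma(z))\geq r/2$. For small $c_2$, Lemma \ref{lem:tame} applies to this ball and again contradicts \eqref{eq:ratio}.

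The claim shows that, for large $j$, the map $F_j$ is quasisymmetric on a connected open neighborhood of $o_j$. This contradicts the choice of $o_j$.
\end{proof}

\section{Counter-examples}\label{sec:example}

We prove Theorem \ref{thm:example}. We use Blankinship's necklaces \cite{Bla}, a metric of the type introduced by Semmes \cite{SemGood}, and the counting argument of Freedman and Skora \cite{FS}, cf.\ \cite{HW}. The new point is that the obstruction survives when consecutive generations are placed at scales that are further and further apart.

Let $I=[0,1]$. In $\R\times\inte I^2$ take a $\Z$-periodic chain of disjoint smooth copies of $\Sp^1\times I^2$, two in each period, each simply linked with its two neighbors. For $m\geq2$ its quotient in $(\R/m\Z)\times I^2$ is Antoine's chain. All boundary components of the exterior of this chain in the solid torus are $\pi_1$-injective. Indeed, this manifold is the exterior of a link in $\Sp^3$ that is non-split by Antoine's theorem \cite[Chapter 18]{Moi}, and the loop theorem applies.

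Starting from $\R^{n-2}\times I^2$, replace a factor $\R\times I^2$ by the chain. Repeat this in each resulting piece with the next factor $\R$, and so on. We get a $\Z^{n-2}$-periodic \emph{necklace} of compact copies of $(\Sp^1)^{n-2}\times I^2$, with $2^{n-2}$ copies in each period. In the quotient by $m\Z^{n-2}$, the regions between consecutive stages are products of a torus and the exterior of Antoine's chain. By van Kampen's theorem, all boundary components of the exterior of the necklace are again $\pi_1$-injective.

Translate the necklace by $\Z^2$ in the last two coordinates. This gives a $\Z^n$-periodic family of pieces $\tau\subset\R^n$. Choose disjoint smooth compact regular neighborhoods $\hat\tau$, periodically and inside the corresponding columns. Let $T=(\R/\Z)^{n-2}\times[0,3]^2$ with its flat metric, and fix $s>0$ with $9\cdot2^{n-2}s^n\leq1/2$. Let $g_*$ be a smooth periodic metric on $\R^n$ that is Euclidean outside the sets $\hat\tau$ and makes each $\tau$ isometric to the scaled copy $sT$.

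Fix large integers $m_k\to\infty$. Embed $T$ in $\Sp^n$ and extend its flat metric to a smooth metric $g_0$. This copy of $T$ is the \emph{block} of generation $0$, and $r_0=1$. Suppose that each block of generation $k$ is isometric to $r_kT$ in the metric $g_k$. Identify it, by a similarity, with
\[
(\R/m_k\Z)^{n-2}\times[0,3m_k]^2,
\]
and replace its metric by $(r_k/m_k)^2g_*$. This defines $g_{k+1}$. The pieces $\tau$ in the block are its \emph{children}, and $r_{k+1}=sr_k/m_k$. A block of generation $k$ has $9\cdot2^{n-2}m_k^n$ children, arranged in $9m_k^2$ necklaces.

The metric $g_k$ has uniformly bounded geometry at scale $r_k$. The length distances $d_k$ and $d_{k+1}$ are $L$-biLipschitz equivalent, with $L$ independent of $k$. Below, $C$ denotes constants independent of $k$ and $l$.

\begin{lemma}\label{lem:metric}
If $l\geq k$, then $C^{-1}d_k-Cr_{k+1}\leq d_l\leq Cd_k+Cr_{k+1}$.
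\end{lemma}

\begin{proof}
We have $g_l=g_k$ outside the sets $\hat\tau$ of generation $k+1$. In the metric $g_k$ these sets are scaled copies of finitely many smooth domains with connected boundary. Their diameters are at most $Cr_{k+1}$, and their mutual distances are at least $r_{k+1}/C$. A path of $g_l$-length $\ell$ therefore meets at most $1+C\ell/r_{k+1}$ of them. This gives the first inequality.

A $g_k$-path with endpoints outside their interiors can be rerouted along their boundaries, at the cost of a bounded factor in length. By using this in each later generation, we can join any point of such a set $\hat\tau$ to $\partial\hat\tau$ by a path of $g_l$-length at most $C\sum_{i>k}r_i\leq Cr_{k+1}$. This gives the second inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
By Lemma \ref{lem:metric} the functions $d_l$ are equicontinuous, and a subsequence converges uniformly to a pseudometric $d$ that satisfies the same inequalities. If $d(x,y)=0$, then $d_0(x,y)\leq CL^kr_{k+1}\to0$. So $X=(\Sp^n,d)$ is a metric $n$-sphere.

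Let $r_{k+1}\leq r\leq r_k$. Up to a bounded factor and an additive error $Cr_{k+2}=o(r)$, the metric $d$ agrees with $d_{k+1}$, and hence with $d_{k-1}$. Since $r=o(r_{k-1})$, the spaces $(\Sp^n,d_{k-1}/r)$ converge to $\R^n$ as $k\to\infty$, for any base points. Thus all weak tangents of $X$ are uniformly biLipschitz equivalent to $\R^n$. Likewise, $B(x,r)$ lies in a contractible $d_{k-1}$-ball inside $B(x,Cr)$ when $r$ is small. So $X$ is linearly locally contractible.

Outside the intersection of all generations, the metrics $g_k$ are locally eventually constant. Let $\mu$ be the resulting volume measure, with no mass on that intersection. The sum of $r_{k+1}^n$ over the children of a block is at most $r_k^n/2$. Summing over descendants gives $\mu(\hat\tau)\leq Cr_k^n$ for $\hat\tau$ of generation $k$, and the collar $\hat\tau\setminus\tau$ gives the reverse bound. Hence $\mu$ equals the $g_{k+1}$-volume outside the sets $\hat\tau$ of generation $k+2$, and the two measures give comparable mass to each of these sets. Their diameters are $o(r)$, so $\mu(B(x,r))\simeq r^n$.

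Suppose that $f\colon X\to\Rb^n$ is quasisymmetric. We may assume that $f(T)\subset\R^n$. Put
\[
\omega_k=\prod_{i<k}9m_i^2,\qquad\nu_k=\prod_{i<k}9\cdot2^{n-2}m_i^n,
\]
so that $\nu_k$ is the number of blocks of generation $k$.

Consider a singular disc in $T$ whose boundary lies in a thin collar of $\partial T$ and is homotopic there to a meridian $\{\mathrm{pt}\}\times\partial[0,3]^2$. We claim that it meets at least $\omega_k$ blocks of generation $k$. Mark the blocks of generation $k$ that it meets. Going backwards, mark an earlier block if each of its necklaces contains a marked child. If $T$ is marked, the claim follows.

If $T$ is not marked, choose a necklace of unmarked children in $T$, then one in each of these children, and so on down to generation $k$. The disc misses all the blocks chosen last. Their exterior in $T$ is a union of necklace exteriors, glued along $\pi_1$-injective boundary components. By van Kampen's theorem the meridian is not contractible in it. This contradiction proves the claim.

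Approximate the image of a meridian disc by a smooth singular disc $\Sigma$ in $f(\inte T)$. The claim applies to $f^{-1}(\Sigma+y)$ for all $y$ in a small ball. Write $\delta_\tau=\diam f(\tau)$. The set of $y$ for which $\Sigma+y$ meets $f(\tau)$ has measure at most $C\delta_\tau^{n-2}$. By Lemma \ref{lem:metric}, for large $k$ each block of generation $k$ has diameter at most $Cr_k$ and contains a ball of radius $r_k/C$. By quasisymmetry, the disjoint sets $f(\tau)$ contain balls of radius $\delta_\tau/C$, so $\sum_\tau\delta_\tau^n\leq C$. Integration in $y$ and H\"older's inequality give
\[
\omega_k\leq C\sum_\tau\delta_\tau^{n-2}\leq C\nu_k^{2/n}.
\]
This is impossible, because $\omega_k/\nu_k^{2/n}=(9/4)^{k(n-2)/n}\to\infty$.
\end{proof}

By \cite{SemCurves}, the space $X$ supports a weak $1$-Poincar\'e inequality, so the duality of moduli from \cite{LR} holds in it. Thus duality does not imply uniformization in dimensions $n\geq3$, even together with (T).

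\end{document}
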